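# Embeddings of nilpotent groups into the trace class and into $L_1$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a finitely generated group of polynomial growth embeds bi-Lipschitzly into the trace class $\mathsf S_1$, or into any noncommutative $L_1$ space, only if it is virtually abelian. For the Heisenberg group this answers a question of Naor and Young. For every group of polynomial growth that is not virtually abelian, we show that balls of radius $n$ have $L_1$ distortion $\gtrsim(\log n)^{1/4}$. We also exhibit groups whose distortion has exact order $(\log n)^{(s-1)/(2s)}$, for every even $s$. Finally, we prove the Naor–Young conjecture on the $L_p$ vertical versus horizontal inequality, and determine the $L_p$ distortion of Heisenberg balls uniformly in $p\in[1,2]$.

## 1. Introduction

Let $\Gamma$ be a finitely generated group with a word metric, and let $B_n$ be its ball of radius $n$. Write $c_E(B_n)$ for the least bi-Lipschitz distortion of an embedding of $B_n$ into a Banach space $E$, and put $c_p=c_{L_p}$.

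### Previous results

Cheeger and Kleiner [CK] proved that the Heisenberg group does not embed bi-Lipschitzly into $L_1$. Cheeger, Kleiner and Naor [CKN] obtained $c_1(B_n)\gtrsim(\log n)^c$ for a small $c>0$. Naor and Young found the exact order: $\sqrt{\log n}$ for the five-dimensional Heisenberg group [NY18], and $(\log n)^{1/4}$ for the three-dimensional one [NY22].

For general groups of polynomial growth that are not virtually abelian, Eriksson-Bique, Gartland, Le Donne, Naples and Nicolussi Golo [E+] proved nonembeddability into $L_1$, without a rate. Extending [LN], Ryoo [Ry] proved
$$\sqrt{(p-1)\log n}\lesssim_\Gamma c_p(B_n)\lesssim_\Gamma\sqrt{\log n}\qquad(1<p\le2)$$
and left the quantitative $L_1$ problem open.

These $L_1$ results all rest on decomposing a map into cuts, which is unavailable in $\mathsf S_1$. Whether the discrete Heisenberg group embeds into $\mathsf S_1$ was left open in [NY18, discussion after Question 13] and [NY22, §1.1.3].

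### New results

**Theorem A.** *Let $\Gamma$ have polynomial growth and not be virtually abelian. For every von Neumann algebra $\mathcal M$ and every $n\ge3$,*
$$c_{\mathcal M_*}(B_n)\gtrsim_\Gamma\Big(\frac{\log n}{\log\log n}\Big)^{1/12}.$$
*In particular, $\Gamma$ does not embed bi-Lipschitzly into $\mathsf S_1$.*

We do not obtain the optimal exponent here. For the three-dimensional Heisenberg group and the target $\mathsf S_1$, it lies between $1/12$ and $1/4$.

**Theorem B.**

1. *If $\Gamma$ has polynomial growth and is not virtually abelian, then $c_1(B_n)\gtrsim_\Gamma(\log n)^{1/4}$.*
2. *If $\Gamma$ is a lattice in a Carnot group of rank two and step $s\ge2$, then $c_1(B_n)\lesssim_\Gamma(\log n)^{(s-1)/(2s)}$.*
3. *For every even $s\ge2$ there is such a lattice with $c_1(B_n)\asymp_\Gamma(\log n)^{(s-1)/(2s)}$.*

Thus $1/4$ is the least possible positive exponent, and each of $\frac14,\frac38,\frac5{12},\dots$ occurs.

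**Theorem C.** *Let $G$ be a Carnot group with horizontal gradient $\nabla$, and let $W$ belong to its $k$-th layer, $k\ge2$. For $f\in C_c^\infty(G)$,*
$$\bigg(\int_0^\infty\Big(\frac{\|f(\cdot\exp(r^kW))-f\|_1}{r}\Big)^{2k}\frac{dr}r\bigg)^{1/(2k)}\lesssim_{G,W}\|\nabla f\|_1 .$$

For the three-dimensional Heisenberg group this is the main inequality of [NY22]. Our proof does not use that result, and it also recovers the five-dimensional inequality of [NY18].

**Theorem D.** *Let $\mathbb H$ be the three-dimensional Heisenberg group, with central generator $Z$. For $1<p\le2$ and $f\in C_c^\infty(\mathbb H)$,*
$$\bigg(\int_0^\infty\frac{\|f(\cdot\exp(tZ))-f\|_p^2}{t}\,\frac{dt}t\bigg)^{1/2}\lesssim(p-1)^{-1/4}\|\nabla f\|_p. \tag{1}$$
*For the discrete Heisenberg group, uniformly in $1\le p\le2$ and $n\ge2$,*
$$c_p(B_n)\asymp\Big(p-1+\frac1{\log n}\Big)^{1/4}\sqrt{\log n}. \tag{2}$$

Inequality (1) is Conjecture 1.4 of [NY22]. By [NY22, §1.1.3], it yields doubling $n$-point subsets of $\ell_1$ that embed into $\ell_4$ with bounded distortion, yet need dimension $n^{c/D^4}$ to embed with distortion $D$ into a subspace of $\ell_1$.

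### Methods

For Theorem A, a nearly optimal operator-valued partition of unity splits a map locally into blocks, each almost constant in one horizontal direction. The duality involved comes from quantum detection theory [YKL]. The scale is found by pigeonholing a monotone quantity, as in [CKN].

For the scalar inequalities we construct a dual unit vector field by small rotations at successively finer scales, in the spirit of Nash [Na] and Bourgain–Brezis [BB]. Stretching automorphisms, and the insertion of bumps aligned with the previous stage in §6, are ideas we take from [NY22].

## 2. Preliminaries

Let $G$ be a simply connected nilpotent Lie group of step at most $s$, with bi-invariant Haar measure. Fix left-invariant vector fields $X_1,\dots,X_d$ with $d\ge2$. They need not generate the Lie algebra $\mathfrak g$. Put
$$\nabla f=(X_1f,\dots,X_df),\qquad \pi(g)f(x)=f(xg).$$
Tuples of vectors in a Banach space carry the $\ell_2$-sum norm.

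Let $F$ be the free nilpotent Lie group of rank $d$ and step $s$. Its Lie algebra is $V_1\oplus\dots\oplus V_s$, where $V_1=\mathbb R^d$ and $V_k\subset(\mathbb R^d)^{\otimes k}$ has the Euclidean norm. Sending the basis vector $\mathbf e_i$ to $X_i$ defines a homomorphism $F\to G$. Through it we interpret $xy$ and $\pi(y)$ for $x\in G$ and $y\in F$.

Let $|y|$ be the Carnot–Carathéodory distance from $y\in F$ to the identity. Every $\alpha\in GL_d(\mathbb R)$ extends to an automorphism $y\mapsto\alpha y$ of $F$, and $|\alpha y|\le\|\alpha\|\,|y|$. The scalar matrix $t$ gives the dilation $\delta_t$. We use the standard estimates
$$\Big|\exp\sum_kW_k\Big|\asymp\max_k\|W_k\|^{1/k}\quad(W_k\in V_k),\qquad \|\pi(y)f-f\|_1\le|y|\,\|\nabla f\|_1. \tag{3}$$
The first of these, rescaled, implies
$$|gyg^{-1}|\lesssim R\,(|y|/R)^{1/s}\qquad\text{if }|g|,|y|\le R. \tag{4}$$

Fix a smooth probability density $\lambda$ on $F$ supported in $\{|y|\le1\}$. Let $\lambda_t$ be its push-forward under $\delta_t$. Then
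$$\|\lambda_t(\cdot\,y)-\lambda_t\|_1\lesssim|y|/t. \tag{5}$$

Suppose that $\Gamma$ has polynomial growth. By the theorems of Gromov and Malcev [Gr, Ra], some finite-index subgroup $\Gamma_0$ is a cocompact lattice in such a group $G$. Let $d_G$ be a left-invariant Riemannian distance. On $\Gamma_0$ it is equivalent to the word metric of $\Gamma$. Balls of radius $r\ge1$ have volume comparable to a fixed power of $r$. If $W$ lies in the $k$-th term of the lower central series but not in the next, then [Gu]
$$d_G(1,\exp(r^kW))\asymp r\qquad(r\ge1). \tag{6}$$
If $\Gamma$ is not virtually abelian, then $G$ is not abelian. We can then choose $X_1,X_2$ so that $Z=[X_1,X_2]$ satisfies (6) with $k=2$.

**Lemma 1.** *Suppose that $B_n$ embeds into $E$ with distortion $D$, and that $X_1\neq0$. There is $f\in C_c^\infty(G;E)$ with finite-dimensional range such that, for $1\le p\le 2$,*
$$\|\pi(g)f-f\|_p\ge\frac{d_G(1,g)}{CD}\,\|\nabla f\|_p>0\qquad\text{whenever }CD\le d_G(1,g)\le n/C.$$
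*The constant $C$ is independent of $E,n,D,p$.*

*Proof.* Normalize the embedding $\varphi$ to be $1$-Lipschitz with $\varphi(1)=0$. Multiply it by $\min\{1,(2-2\ell(\gamma)/n)_+\}$, where $\ell$ is word length, and extend by zero. This gives a $3$-Lipschitz map $\tilde\varphi$ on $\Gamma$ that agrees with $\varphi$ on $B_{n/2}$.

Choose $0\le\chi\in C_c^\infty(G)$ with $\sum_{\gamma\in\Gamma_0}\chi(\gamma^{-1}x)=1$, and set $f(x)=\sum_{\gamma\in\Gamma_0}\chi(\gamma^{-1}x)\tilde\varphi(\gamma)$. Then $\|\nabla f\|\lesssim1$ pointwise, and $f$ is supported in a ball of radius $O(n)$. For $x,g$ in a ball of radius $cn$,
$$\|f(xg)-f(x)\|\ge c\,d_G(1,g)/D-O(1).$$
The two balls have comparable volume. ∎

In §§3–4, implicit constants depend only on $d$ and $s$.

## 3. Noncommutative $L_1$: proof of Theorem A

Let $E$ be the space of bounded Hermitian functionals on a von Neumann algebra $\mathcal M$. Taking real and imaginary parts embeds $\mathcal M_*$, with distortion at most $2$, into the Hermitian functionals on $\mathcal M\oplus\mathcal M$. It therefore suffices to treat targets of the form $E$. In this section $d=2$ and $Z=[X_1,X_2]$.

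Let $m$ be a positive multiple of $4$, and put $v_k=(\cos\frac{2\pi k}m,\sin\frac{2\pi k}m)$ for $k\in\mathbb Z/m\mathbb Z$. A *partition* is a family $e=(e_k)$ of positive elements of $\mathcal M$ with $\sum e_k=1$. For $U\in E^2$, define
$$\ell_e(U)=\sum_k(v_k\cdot U)(e_k),\qquad N(U)=\sup_e\ell_e(U).$$
The function $N$ is convex. Also $0\le N(U)\le2\|U\|$, because both coordinates of $\sum v_ke_k$ are contractions.

Given a partition and $\omega\in\mathcal M^*$, define the blocks $\omega^{kl}(a)=\omega(e_kae_l)$. We apply this notation coordinatewise to pairs. Then $\omega=\sum_{k,l}\omega^{kl}$ and $\|\omega^{kl}\|\le\|\omega\|$. By Cauchy–Schwarz and $e_k^2\le e_k$,
$$\|\omega^{kl}\|\le\sqrt{\omega(e_k)\,\omega(e_l)}\qquad(\omega\ge0). \tag{7}$$

**Lemma 2.** *There are symmetric matrices $\alpha_{kl}\in SL_2(\mathbb R)$, depending only on $m$, with $\|\alpha_{kl}\|\le m^{3/2}$, such that for every $U\in E^2$ and every partition $e$,*
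$$\sum_{k,l}\|(\alpha_{kl}U)^{kl}\|\lesssim m^{-1/2}N(U)+m^{11/2}\big(N(U)-\ell_e(U)\big).$$

*Proof.* Write $N=N(U)$, $\Delta=N-\ell_e(U)$ and $U_k=v_k\cdot U$. On the positive cone of $\mathcal M$ consider
$$P(a)=\sup\Big\{\sum U_k(a_k):a_k\ge0,\ \sum a_k=a\Big\}.$$
This function is concave, positively homogeneous and locally bounded. By Hahn–Banach it has a supergradient $\phi\in E$ at the interior point $1$. Homogeneity gives $\phi(1)=N$ and $\phi\ge P$. Hence
$$\tau_k:=\phi-U_k\ge0,\qquad \tau_k+\tau_{k+m/2}=2\phi .$$
Set $\mu_k=\phi(e_k)$ and $\Delta_k=\tau_k(e_k)$. These numbers are nonnegative, with $\sum\mu_k=N$ and $\sum\Delta_k=\Delta$.

Since $2U_j=\tau_{j+m/2}-\tau_j$, inequality (7) with $j=0$ and $j=m/4$ gives
$$\|(u\cdot U)^{kl}\|\lesssim\sqrt{\mu_k\mu_l}\qquad\text{for every unit }u\in\mathbb R^2. \tag{8}$$
Next, the identity
$$\tau_k+\tau_{2l-k}=2(v_k\cdot v_l)\,\tau_l+|v_k-v_l|^2\phi$$
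and the positivity of $\tau_{2l-k}$ give
$$\tau_k(e_l)\le2\Delta_l+|v_k-v_l|^2\mu_l. \tag{9}$$

Let $u_{kk}$ be the unit vector in the direction $v_{k+1}-v_{k-1}$. As $U_{k+1}-U_{k-1}=\tau_{k-1}-\tau_{k+1}$, estimates (7) and (9) yield
$$\|(u_{kk}\cdot U)^{kk}\|\lesssim m\Delta_k+\mu_k/m. \tag{10}$$
For $k\ne l$, let $u_{kl}$ be the unit vector in the direction $v_k-v_l$. As $U_k-U_l=\tau_l-\tau_k$ and $|v_k-v_l|\gtrsim1/m$, the same estimates yield
$$\|(u_{kl}\cdot U)^{kl}\|\lesssim\sqrt{\Delta_k\mu_l}+\sqrt{\Delta_l\mu_k}+m\sqrt{\Delta_k\Delta_l}. \tag{11}$$

Let $\alpha_{kl}$ have eigenvalue $R_{kl}$ on $u_{kl}$ and $R_{kl}^{-1}$ on its orthogonal complement, where $R_{kk}=m^{1/2}$ and $R_{kl}=m^{3/2}$ for $k\neq l$. By (8), (10), (11) and Cauchy–Schwarz, the sum in the lemma is at most a constant times
$$m^{1/2}(m\Delta+N/m)+m^{-1/2}N+m^{3/2}\big(m\sqrt{N\Delta}+m^2\Delta\big)+m^{-3/2}\,mN.$$
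To finish, use $m^{5/2}\sqrt{N\Delta}\le m^{-1/2}N+m^{11/2}\Delta$. ∎

**Proposition 3.** *Let $b=2s(s+6)$. For every $f\in C_c^\infty(G;E)$ and $r_0>0$, there is $r\in[r_0,r_0m^{bm^6}]$ with*
$$\|\pi(\exp(r^2Z))f-f\|_1\lesssim r\,m^{-1/2}\|\nabla f\|_1.$$

*Proof.* Normalize so that $\|\nabla f\|_1=1$, and let $S_t=\int_F\pi(y)\lambda_t(y)\,dy$.

*Step 1: choice of scale.* Put $t_j=r_0m^{bj}$ and $U^{(j)}=S_{t_j}\cdots S_{t_0}\nabla f$. By convexity, the numbers $\int_GN(U^{(j)})\in[0,2]$ are nonincreasing. So there is $j<m^6$ such that, with $U=U^{(j)}$ and $T=t_{j+1}$,
$$\int_GN(U)-\int_GN(S_TU)\le2m^{-6}. \tag{12}$$
Set
$$r=t_jm^{b/2},\qquad h=rm^{-s},\qquad z=\exp(r^2[\mathbf e_1,\mathbf e_2]),\qquad w=\frac{\pi(z)f-f}r.$$
For $|y|\le h$, (3) and (4) give $r\|\pi(y)w-w\|_1\le|z^{-1}yz|+|y|\lesssim r/m$. Thus
$$\|w-S_hw\|_1\lesssim1/m. \tag{13}$$

*Step 2: a different path for each block.* Fix a horizontal path $\gamma:[0,1]\to F$ from $1$ to $\exp[\mathbf e_1,\mathbf e_2]$, with bounded horizontal velocity $\dot\gamma(t)\in\mathbb R^2$. Since $\det\alpha_{kl}=1$, each path $\gamma_{kl}=\delta_r\alpha_{kl}\gamma$ ends at $z$. Also $|\gamma_{kl}(t)|\lesssim m^{3/2}r$. For every $k,l$ we therefore have
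$$w=\int_0^1\dot\gamma(t)\cdot\pi(\gamma_{kl}(t))\,\alpha_{kl}\nabla f\,dt.$$
Define
$$w_{kl}=\int_0^1\dot\gamma(t)\cdot S_h\pi(\gamma_{kl}(t))\,\alpha_{kl}U\,dt.$$

The function $U$ is an average of translates $\pi(y)\nabla f$ with $|y|\le2t_j$. For such $y$ and $g=\gamma_{kl}(t)$, write $S_h\pi(g)\pi(y)=S_h\pi(gyg^{-1})\pi(g)$. By (4) and (5), this operator differs from $S_h\pi(g)$, in operator norm on $L_1$, by at most a constant times
$$|gyg^{-1}|/h\lesssim m^{3/2+s-b/(2s)}=m^{-9/2}.$$
Hence $\|S_hw-w_{kl}\|_1\lesssim m^{-3}$.

Decompose $S_hw$ into blocks and use (13). For every partition $e$ we obtain the pointwise bound
$$\|w(x)\|\le\sum_{k,l}\|w_{kl}(x)^{kl}\|+\mathcal E(x), \tag{14}$$
where $\mathcal E=\|w-S_hw\|+\sum_{k,l}\|S_hw-w_{kl}\|$. The function $\mathcal E$ does not depend on $e$, and $\int\mathcal E\lesssim1/m$.

*Step 3: averaging.* Fix $e$ and apply $S_T$ to (14). The $(k,l)$ term is at most a constant times
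$$\int_0^1S_TS_h\pi(\gamma_{kl}(t))\,\|(\alpha_{kl}U)^{kl}\|\,dt.$$
By (5), the kernels of $S_TS_h\pi(\gamma_{kl}(t))$ and $S_T$ differ by $O(m^{3/2}r/T)$ in $L_1(F)$. Moreover $\|(\alpha_{kl}U)^{kl}\|\lesssim m^{3/2}\|U\|$. So replacing each of these operators by $S_T$ causes a total error bounded by a function that is independent of $e$ and has integral $O(m^{5-b/2})=O(1/m)$.

Lemma 2 and the linearity of $\ell_e$ now give, for every $x$ and $e$,
$$S_T\|w\|(x)\lesssim m^{-1/2}S_TN(U)(x)+m^{11/2}\big[S_TN(U)(x)-\ell_e(S_TU(x))\big]+\mathcal E'(x).$$
Here $\mathcal E'$ is independent of $e$, and $\int\mathcal E'\lesssim1/m$. At each $x$ take the infimum over $e$, which replaces $\ell_e$ by $N$. Integrating and using (12) gives $\|w\|_1\lesssim m^{-1/2}$. ∎

*Proof of Theorem A.* Suppose that $B_n$ embeds into $E$ with distortion $D$. We may assume that $n$ is large and $D\le\log n$. Choose $X_1,X_2$ as after (6), and take $f$ from Lemma 1.

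Let $m$ be the largest multiple of $4$ with $m^{bm^6}\le\sqrt n$, so that $m\asymp(\log n/\log\log n)^{1/6}$. Apply Proposition 3 with $r_0$ a large constant multiple of $D$. By (6), Lemma 1 applies to $g=\exp(r^2Z)$ at the resulting scale $r$. Hence $1/D\lesssim m^{-1/2}$. ∎

## 4. The main scalar inequality

For a unit vector $v\in\mathbb R^d$, let $P_v$ be the orthogonal projection onto $v^\perp$. For $0<\varepsilon\le1$ and $L>0$, let $\alpha(v,\varepsilon,L)$ be the symmetric matrix with eigenvalue $\varepsilon L$ on $v$ and $L$ on $v^\perp$. Estimating the components along $v'$ and $v'^\perp$ separately gives
$$\|\alpha(v',\varepsilon',L')^{-1}\alpha(v,\varepsilon,L)\|\le\frac L{L'}\Big(1+\frac{\varepsilon+|v-v'|}{\varepsilon'}\Big). \tag{15}$$

Call $g\in G$ *$(\varepsilon,L)$-reachable* if, for **every** unit vector $v$, it is the image of $\alpha(v,\varepsilon,L)z$ for some $z\in F$ with $|z|\le1$. Inverses of reachable elements are reachable.

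**Theorem 4.** *There is $M=M(d,s)$ with the following property. For $1\le j\le J$, let $0<t_j\le\varepsilon_j\le1$ and $L_j>0$ satisfy*
$$\varepsilon_{j+1}\le2\varepsilon_j,\qquad t_{j+1}\ge t_j/2,\qquad L_{j+1}\le L_j/M.$$
*Let $g_j$ be $(\varepsilon_j,L_j)$-reachable. Let $D_j=\int\pi(c)\,d\nu_j(c)$, where $\nu_j$ is a signed measure of total variation at most $1$, carried by central $(\varepsilon_j,L_j)$-reachable elements. Then every real $f\in C_c^\infty(G)$ satisfies*
$$\sum_j\frac{t_j}{L_j}\|(\pi(g_j)-1)D_jf\|_1\lesssim\Big(1+\sum_jt_j^2\Big)\|\nabla f\|_1+\sum_jt_j\varepsilon_j\|D_j\nabla f\|_1. \tag{16}$$

Theorems B and C use only the case $D_j=\mathrm{Id}$ and $t_j=\varepsilon_j$. We first need a representation formula.

**Lemma 5.** *There is $\Lambda\ge2$ such that for every $z\in F$ with $|z|\le1$ there is $K_z\in L_1(F;\mathbb R^d)$, supported in $\{|y|\le\Lambda-1\}$, satisfying*
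$$u(z)-u(1)=\int_FK_z\cdot\nabla u\quad(u\in C^\infty(F)),\qquad\|K_z\|_1\lesssim1,\qquad\|K_z(\cdot\,y)-K_z\|_1\lesssim|y|^{1/2}.$$

*Proof.* Suppose that $\psi\in C_c^\infty(F)$ has integral zero. Then $\int\psi u=\int\kappa\cdot\nabla u$ for all smooth $u$, for some $\kappa\in C_c^\infty(F;\mathbb R^d)$. Indeed, in exponential coordinates $\psi$ is the Euclidean divergence of a smooth field supported in a cube. Each coordinate derivative is a combination, with polynomial coefficients, of nonempty products of horizontal derivatives. Integrate by parts all but the innermost one. This construction takes bounded families of test functions to bounded families.

Let $\kappa$ correspond to $\lambda_{1/2}-\lambda$, and let $\kappa_t$ be its $L_1$-normalized dilate. Rescaling and telescoping give
$$u(1)-\int\lambda u=\int K\cdot\nabla u,\qquad K=\sum_{i\ge0}2^{-i}\kappa_{2^{-i}}.$$
Here $\|K(\cdot\,y)-K\|_1\lesssim\sum_i\min(2^{-i},|y|)\lesssim|y|^{1/2}$. Let $\kappa^z$ correspond to $\lambda(z^{-1}\cdot)-\lambda$, and take $K_z=K(z^{-1}\cdot)-K+\kappa^z$. ∎

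*Proof of Theorem 4.* We construct Borel maps $\sigma_1,\dots,\sigma_{J+1}:G\to S^{d-1}$, with $\sigma_1$ constant. For $j\le J$ we maintain the following property.

$(H_j)$ *If $v$ is a unit vector with $|\sigma_j(x)-v|\le\varepsilon_j$, and $|y|\le\Lambda$, then*
$$|\sigma_j(x\,\alpha(v,\varepsilon_j,L_j)y)-\sigma_j(x)|\le t_j\sqrt{|y|/\Lambda}.$$

No implicit constant below depends on $M$. Assume $(H_j)$, and omit the index $j$.

*Step 1: a test field almost orthogonal to $\sigma$.* Let $\{v_k\}$ be a maximal $\varepsilon$-separated subset of the sphere. Partition $G$ into Borel sets $A_k$ such that $|\sigma-v_k|\le\varepsilon$ on $A_k$. Put $\alpha_k=\alpha(v_k,\varepsilon,L)$, and choose $|z_k|\le1$ so that $\alpha_kz_k$ maps to $g$.

With $h=\operatorname{sign}((\pi(g)-1)Df)$, define
$$\phi_k(x)=\frac1L\int_F(h1_{A_k})\big(x(\alpha_ky)^{-1}\big)\,\alpha_kK_{z_k}(y)\,dy,\qquad\psi_k=D^*\phi_k,$$
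where $D^*=\int\pi(c^{-1})\,d\nu(c)$. Put $\phi=\sum\phi_k$ and $\psi=\sum\psi_k$.

Apply Lemma 5 to $y\mapsto Df(x\,\alpha_ky)$, multiply by $h(x)1_{A_k}(x)$, and integrate in $x$. Since $D$ commutes with $\nabla$, summing over $k$ gives
$$\frac1L\|(\pi(g)-1)Df\|_1=\int_G\phi\cdot D\nabla f. \tag{17}$$
Lemma 5 also gives
$$|\phi_k|\lesssim1,\qquad|\phi_k\cdot v_k|\lesssim\varepsilon,\qquad|\phi_k(x\,\alpha_ky)-\phi_k(x)|\lesssim|y|^{1/2}. \tag{18}$$
The same bounds hold for $\psi_k$, because $\nu$ is carried by the center.

Both $\phi_k$ and $\psi_k$ vanish outside $A_k\cdot\alpha_k\{|y|\le\Lambda\}$. On this set $|\sigma-v_k|\le2\varepsilon$, by $(H_j)$. So only $O(1)$ indices $k$ contribute at each point, and
$$|\phi|+|\psi|\lesssim1,\qquad|\phi\cdot\sigma|\lesssim\varepsilon. \tag{19}$$
By $(H_j)$ with $v=\sigma(x)$, we also have $|\sigma(xc^{-1})-\sigma(x)|\le t$ for reachable $c$. Thus
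$$|D^*(P_\sigma\phi)-P_\sigma\psi|\lesssim t. \tag{20}$$

*Step 2: rotation.* Define
$$\sigma_{j+1}=\frac{\sigma+tP_\sigma\psi}{|\sigma+tP_\sigma\psi|}=\sigma+tP_\sigma\psi+O(t^2). \tag{21}$$
In (17), use (19) to replace $\phi$ by $P_\sigma\phi$. Then move $D$ to the other factor and use (20) and (21). This gives
$$\frac tL\|(\pi(g)-1)Df\|_1=\int_G(\sigma_{j+1}-\sigma_j)\cdot\nabla f+O\big(t^2\|\nabla f\|_1+t\varepsilon\|D\nabla f\|_1\big). \tag{22}$$

*Step 3: verification of $(H_{j+1})$.* Let $|\sigma_{j+1}(x)-v|\le\varepsilon_{j+1}$ and $|y|\le\Lambda$, and put $x'=x\,\alpha(v,\varepsilon_{j+1},L_{j+1})y$. Then $|\sigma(x)-v|\lesssim\varepsilon$. By (15), for every unit vector $v'$ within $3\varepsilon$ of $\sigma(x)$ we can write
$$x'=x\,\alpha(v',\varepsilon,L)y',\qquad|y'|\lesssim|y|/M.$$

First take $v'=\sigma(x)$. If $M$ is large, $(H_j)$ shows that $|\sigma(x')-\sigma(x)|$ is at most $\varepsilon$ and is $O(t\sqrt{|y|/M})$. Consequently, any $k$ for which $\psi_k(x)$ or $\psi_k(x')$ is nonzero has $|v_k-\sigma(x)|\le3\varepsilon$. There are $O(1)$ such $k$. Taking $v'=v_k$ for each of them, (18) gives
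$$|\psi(x')-\psi(x)|\lesssim\sqrt{|y|/M}.$$

On the bounded range in question, (21) is a Lipschitz function of $(\sigma,t\psi)$. Hence
$$|\sigma_{j+1}(x')-\sigma_{j+1}(x)|\lesssim t_j\sqrt{|y|/M}.$$
Since $t_j\le2t_{j+1}$, this proves $(H_{j+1})$ once $M=M(d,s)$ is large enough.

Finally, sum (22) over $j$. The integrals telescope to a quantity bounded by $2\|\nabla f\|_1$. ∎

## 5. Consequences

Fix a power of two $Q\ge2M$. Given a finite sequence $c_j\ge0$ with $\sum c_j^2=1$, set
$$t_j=\max_i2^{-|i-j|}c_i. \tag{23}$$
Then $c_j\le t_j\le1$, the ratios $t_{j+1}/t_j$ lie in $[\frac12,2]$, and $\sum t_j^2\le2$.

**Corollary 6.** *Let $0\le\beta<1$ and $q=2/(1-\beta)$. Let $g:(0,\infty)\to G$ be continuous, with $g(r)$ being $(\varepsilon,Ar\varepsilon^{-\beta})$-reachable for all $r>0$ and $0<\varepsilon\le1$. Then*
$$\bigg(\int_0^\infty\Big(\frac{\|\pi(g(r))f-f\|_1}r\Big)^q\frac{dr}r\bigg)^{1/q}\lesssim A\|\nabla f\|_1. \tag{24}$$
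*If, in the setting of Lemma 1, also $d_G(1,g(r))\asymp r$ for $r\ge1$, then $c_1(B_n)\gtrsim(\log n)^{1/q}$.*

*Proof.* Let $r_j=rQ^{-j}$, with $j$ in a finite interval of integers, and put $a_j=\|\pi(g(r_j))f-f\|_1/r_j$. Apply Theorem 4 with (23), $\varepsilon_j=t_j$, $L_j=Ar_jt_j^{-\beta}$ and $D_j=\mathrm{Id}$. It gives
$$\sum_jc_j^{1+\beta}a_j\lesssim A\|\nabla f\|_1.$$
The exponents $2/(1+\beta)$ and $q$ are conjugate, so $\|(a_j)\|_q\lesssim A\|\nabla f\|_1$. Let the interval increase to $\mathbb Z$, and integrate the $q$-th power over $r\in[1,Q]$ against $dr/r$. This proves (24).

By Minkowski's inequality, (24) also holds for $L_1$-valued $f$. If $B_n$ embeds into $L_1$ with distortion $D$, Lemma 1 now gives $D^q\gtrsim\log(n/(C'D))$. This implies the last assertion. ∎

### Proof of Theorem C and Theorem B(1)

Use an orthonormal basis of $\mathbb R^d$ containing $v$. For $k\ge2$, the space $V_k$ is spanned by brackets of basis vectors in which $v$ occurs at most $k-1$ times. So the self-adjoint action of $\alpha(v,\varepsilon,L)$ on $V_k$ has all eigenvalues at least $L^k\varepsilon^{k-1}$.

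By (3), if $W$ lies in the image of $V_k$, then $\exp(r^kW)$ is $(\varepsilon,Ar\varepsilon^{-(k-1)/k})$-reachable for some $A=A(W)$. Corollary 6 applies with $q=2k$, which proves Theorem C.

This argument does not require $G$ to be a Carnot group. Taking $d=k=2$ and $W=[X_1,X_2]$ as after (6) proves Theorem B(1). ∎

*Remark.* In the five-dimensional Heisenberg group, every hyperplane of $V_1=\mathbb C^2$ contains a complex line. So the center satisfies the hypothesis of Corollary 6 with $\beta=0$. This gives $q=2$, as in [NY18].

### The lower bound in Theorem B(3)

Let $d=2$ and let $s$ be even. The polynomial map $u\mapsto\operatorname{ad}_u^{s-2}[\mathbf e_1,\mathbf e_2]$ induces a nonzero $SL_2$-equivariant linear map $\operatorname{Sym}^{s-2}\mathbb R^2\to V_s$. By irreducibility this map is injective. It is defined over $\mathbb Q$, and $|u|^{s-2}$ is a polynomial with rational coefficients. Hence there is a rational linear functional $\ell$ on $V_s$ with
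$$\ell\big(\operatorname{ad}_u^{s-2}[\mathbf e_1,\mathbf e_2]\big)=|u|^{s-2}\qquad(u\in\mathbb R^2).$$

The quotient $G=F/\exp(\ker\ell)$ is a Carnot group of rank two and step $s$. It has a lattice by Malcev's rationality criterion [Ra]. Let $W$ be the element of its last layer with $\ell(W)=1$.

For every positively oriented orthonormal basis $(u,v)$, the vector $\operatorname{ad}_u^{s-1}v$ maps to $W$. It is an eigenvector of $\alpha(v,\varepsilon,L)$ with eigenvalue $L^s\varepsilon$. Therefore $\exp(r^sW)$ is $(\varepsilon,Ar\varepsilon^{-1/s})$-reachable. Corollary 6 with $\beta=1/s$ gives $c_1(B_n)\gtrsim(\log n)^{(s-1)/(2s)}$. ∎

### Proof of (1) and of the lower bound in (2)

*Step 1: transfer to $L_p$.* Inequality (16) remains true with $\|\cdot\|_p$ in place of $\|\cdot\|_1$, uniformly in $1\le p\le2$. We use the averaging device of [NY22, Appendix A].

By integration and approximation by finite-rank conditional expectations, (16) holds for functions in $C_c^\infty(G;L_1)$. Let $I:L_p(G)\to L_1$ be a linear isometric embedding. Let $\zeta_R$ be a smooth cutoff with bounded gradient, equal to $1$ on the ball of radius $R$ and supported in the ball of radius $R+2$. Apply (16) to
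$$x\longmapsto\zeta_R(x)\,I(\pi(x)f).$$
Away from a boundary shell of bounded thickness, each integrand on the ball is constant and equals the corresponding $L_p$ norm. On the shell the integrands are bounded independently of $R$. By polynomial growth, the relative volume of the shell tends to zero along a sequence $R\to\infty$. Dividing by the volume of the ball proves the claim.

*Step 2: a square function estimate.* Let $G=\mathbb H$ and $1<p\le2$. Put
$$T_t=\pi(\exp(tZ)),\qquad A_t=\frac1t\int_0^tT_u\,du,\qquad\mathcal D_t=\tfrac12(1-T_t)A_t.$$
The Ball–Carlen–Lieb inequality [BCL] states that
$$\Big\|\frac{x+y}2\Big\|_p^2+(p-1)\Big\|\frac{x-y}2\Big\|_p^2\le\frac{\|x\|_p^2+\|y\|_p^2}2.$$
Since $A_{2t}=\frac12(1+T_t)A_t$, it gives $(p-1)\|\mathcal D_th\|_p^2\le\|A_th\|_p^2-\|A_{2t}h\|_p^2$. With $r_j=rQ^{-j}$ and $D_j=\mathcal D_{r_j^2}$, telescoping yields
$$(p-1)\sum_j\|D_j\nabla f\|_p^2\lesssim\|\nabla f\|_p^2. \tag{25}$$

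Apply the $L_p$ version of (16) with (23) and
$$g_j=\exp(r_j^2Z),\qquad\varepsilon_j=\max\{t_j,\sqrt{p-1}\},\qquad L_j=Ar_j\varepsilon_j^{-1/2}.$$
The reachability hypotheses hold for a large absolute constant $A$, by the proof of Theorem C. By (25) and Cauchy–Schwarz, the right side of (16) is $O(\|\nabla f\|_p)$.

Write $b(t)=t^{-1/2}\|(1-T_t)\mathcal D_tf\|_p$. We have shown that $(p-1)^{1/4}\sum c_jb(r_j^2)\lesssim\|\nabla f\|_p$. Duality and integration in $r$ give
$$\|b\|_{L_2(dt/t)}\lesssim(p-1)^{-1/4}\|\nabla f\|_p. \tag{26}$$

*Step 3: removing $\mathcal D_t$.* In the central variable, the Fourier multiplier of $(1-T_1)\mathcal D_1$ is $(e^{i\xi}-1)^3/(2i\xi)$. It does not vanish on $1\le|\xi|\le2$. Choose an even smooth $\chi$ supported there, with $\int_0^\infty\chi(t)\,dt/t=1$, and let $R_t$ have multiplier $\chi(t\xi)$. Dividing the multipliers gives
$$\|R_tf\|_p+t\|ZR_tf\|_p\lesssim\sqrt t\,b(t).$$
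Since $f=\int_0^\infty R_tf\,dt/t$ in $L_2$, it follows that
$$\frac{\|(1-T_u)f\|_p}{\sqrt u}\lesssim\int_0^\infty\min\Big\{\sqrt{t/u},\sqrt{u/t}\Big\}\,b(t)\,\frac{dt}t.$$
Young's inequality and (26) prove (1).

By Minkowski's inequality, (1) extends to $L_p$-valued functions. Lemma 1 then gives $c_p(B_n)\gtrsim(p-1)^{1/4}\sqrt{\log n}$. Also $c_p(B_n)\ge c_1(B_n)\gtrsim(\log n)^{1/4}$, since $L_p$ embeds isometrically into $L_1$. Together these give the lower bound in (2). ∎

## 6. Matching embeddings

The next proposition completes the proofs of Theorems B and D.

**Proposition 7.** *Let $\Gamma$ be a lattice in a Carnot group $G$ of rank two and step $s\ge2$. For $1\le p\le2$ and $n\ge2$,*
$$c_p(B_n)\lesssim_\Gamma\Big(p-1+\frac1{\log n}\Big)^{1/(2s)}\sqrt{\log n}.$$

*Proof.* Let $X_1,X_2$ be a basis of the first layer. Put
$$\varepsilon^2=\min\Big\{1,\ p-1+\frac1{\log n}\Big\},\qquad\theta=\frac c{\varepsilon\sqrt{\log n}},\qquad r_j=nM^{-j},$$
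where $c$ is a small constant and $M$ is a large one.

*Step 1: adapted metrics and bumps.* For a unit vector $v$, let $\rho_v$ be the Carnot–Carathéodory metric on $G$ in which $v$ and $v^\perp/\varepsilon$ are orthonormal. Its $r$-ball at the identity is the image of $\alpha(v,\varepsilon,r/\varepsilon)\{|y|\le1\}$. Since $F$ is doubling, these metrics are doubling uniformly in $v$ and $\varepsilon$. By (15),
$$\rho_{v'}\le(2+|v-v'|/\varepsilon)\,\rho_v. \tag{27}$$

With $\alpha=\alpha(v,\varepsilon,r/\varepsilon)$, define
$$u_{v,r}(x)=\int_F1_{\{\rho_v(1,\cdot)\le2r\}}(x\,\alpha y)\,\lambda(y)\,dy.$$
This smooth function equals $1$ on the $r$-ball and is supported in the $3r$-ball. Derivatives of $y\mapsto u_{v,r}(x\,\alpha y)$ can be moved onto $\lambda$. Therefore
$$r\nabla u_{v,r}=\xi v+\varepsilon\eta v^\perp, \tag{28}$$
where $\xi$ and $\eta$ are $O(1)$ and are $O(1/r)$-Lipschitz for $\rho_v$.

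*Step 2: the random construction.* Let $f_0$ be the first horizontal coordinate. We construct smooth random functions $f_j$ with $\nabla f_j=\mu_j\sigma_j$, where $\mu_j>0$ and $|\sigma_j|=1$. They will have the following property.

$(I_j)$ *If $|\sigma_j(x)-v|\le2\varepsilon$ and $\tau=\rho_v(x,x')/(3r_j)\le1$, then*
$$|\log\mu_j(x')-\log\mu_j(x)|\le\tau,\qquad|\sigma_j(x')-\sigma_j(x)|\le\varepsilon\tau.$$

Fix a maximal $\varepsilon$-separated set $\{v_k\}$ in the circle. For each $k$, fix a maximal $r_j$-separated set $\mathcal P_{j,k}$ in $(G,\rho_{v_k})$. Call $(k,y)$ *active* if $y\in\mathcal P_{j,k}$ and $|\sigma_j(y)-v_k|\le2\varepsilon$. Using new independent random signs, set
$$f_{j+1}(x)=f_j(x)+\theta r_j\sum_{(k,y)\text{ active}}\pm\,\mu_j(y)\,u_{v_k,r_j}(y^{-1}x).$$

If the support of an active term contains $x$, then $(I_j)$ gives $|\sigma_j(x)-v_k|\le3\varepsilon$ and $\mu_j(y)\asymp\mu_j(x)$. By doubling, there are $O(1)$ such terms. Thus (28) gives
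$$\nabla f_{j+1}=\mu_j\big((1+a)\sigma_j+b\big),\qquad b\perp\sigma_j,\qquad|a|\lesssim\theta,\qquad|b|\lesssim\theta\varepsilon. \tag{29}$$
Choose $c$ so that $|a|\le\frac12$. Then $\mu_{j+1}>0$ and $|\sigma_{j+1}-\sigma_j|\lesssim\varepsilon$.

To verify $(I_{j+1})$, let $x,x',v,\tau$ be as in its hypothesis. By (27), $\rho_{v'}(x,x')\lesssim r_j\tau/M$ for every $v'$ within $4\varepsilon$ of $\sigma_j(x)$. By $(I_j)$, both $\log\mu_j$ and $\sigma_j/\varepsilon$ change by $O(\tau/M)$ between $x$ and $x'$. For large $M$, every term contributing at either point therefore has $|v_k-\sigma_j(x)|\le4\varepsilon$, and its functions $\xi,\eta$ also change by $O(\tau/M)$.

The quantities $a$ and $b/\varepsilon$ are sums of $O(1)$ terms of the respective forms
$$\pm\theta\,\frac{\mu_j(y)}{\mu_j}\,\sigma_j\cdot(\xi v_k+\varepsilon\eta v_k^\perp),\qquad\pm\theta\,\frac{\mu_j(y)}{\mu_j}\Big(\xi\,\frac{P_{\sigma_j}v_k}\varepsilon+\eta P_{\sigma_j}v_k^\perp\Big).$$
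All factors are bounded and change by $O(\tau/M)$. By (29), $\log\mu_{j+1}$ and $\sigma_{j+1}/\varepsilon$ then change by $O(\tau/M)$ as well. The constants do not depend on $M$, so $(I_{j+1})$ holds for large $M$.

*Step 3: the Lipschitz bound.* Conditionally on $f_j$, the variable $a(x)$ has mean zero. Also
$$\big((1+a)^2+|b|^2\big)^{p/2}\le1+pa+C(p-1)a^2+C|b|^2.$$
Since $p-1\le\varepsilon^2$, we get
$$\mathbb E\,\mu_{j+1}(x)^p\le(1+C\theta^2\varepsilon^2)\,\mathbb E\,\mu_j(x)^p.$$
Choose $J\asymp\log n$ so that $r_{J-1}$ is less than a sufficiently small constant times $\varepsilon$. Then $\mathbb E\mu_J(x)^p\lesssim1$ for all $x$. Integrating along horizontal paths shows that $x\mapsto f_J(x)$ is an $O(1)$-Lipschitz map into $L_p$ of the probability space.

*Step 4: the lower bound.* Suppose that $j<J$ and $\rho_v(x,x')>4r_j$ for all $v$. Condition on $f_j$. Choose $k$ with $|\sigma_j(x)-v_k|\le\varepsilon$, and $y\in\mathcal P_{j,k}$ with $\rho_{v_k}(x,y)\le r_j$. By $(I_j)$, the pair $(k,y)$ is active and $\mu_j(y)\gtrsim\mu_j(x)$. Its bump equals $1$ at $x$ and $0$ at $x'$.

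Averaging over the sign of this term, and using that $(f_j)$ is a martingale, we obtain
$$\mathbb E|f_J(x)-f_J(x')|\ge\mathbb E|f_{j+1}(x)-f_{j+1}(x')|\gtrsim\theta r_j\,\mathbb E\mu_j(x)\ge\theta r_j. \tag{30}$$
The last step uses $\mathbb E\mu_j(x)\ge|\mathbb E\nabla f_j(x)|=1$.

Let $x,x'\in B_n$ have word distance $\Delta\in[1,2n]$. Write $x^{-1}x'=\exp\sum W_k$ by layers, so that $\Delta\asymp\max_k\|W_k\|^{1/k}$. If the maximum occurs at $k=1$, the abelianization $G\to\mathbb R^2$ separates $x$ and $x'$ by $\gtrsim\Delta$.

Otherwise it occurs at some $k\ge2$. Every nonzero bracket of length $k$ in $v,v^\perp$ contains $v$. So $\alpha(v,\varepsilon,r/\varepsilon)$ has norm at most $r^k\varepsilon^{1-k}$ on $V_k$, and hence
$$\rho_v(x,x')\gtrsim\varepsilon^{1-1/s}\Delta\qquad\text{for all }v.$$
Apply (30) with $r_j$ comparable to a small constant times $\varepsilon^{1-1/s}\Delta$. It shows that $f_J$ separates $x$ and $x'$ by $\gtrsim\theta\varepsilon^{1-1/s}\Delta$.

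The direct sum of $f_J$ and the abelianization therefore embeds $B_n$ into $L_p$ with distortion
$$\lesssim\theta^{-1}\varepsilon^{-1+1/s}\asymp\varepsilon^{1/s}\sqrt{\log n}.\qquad∎$$
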